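\documentclass{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathbb W}
\newcommand{\G}{\mathbb G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\Gin}{\Gamma_{\rm in}}
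\newcommand{\Gout}{\Gamma_{\rm out}}
\newcommand{\gin}{g^{\rm in}}
\newcommand{\rs}{r^{\rm sorp}}
\newcommand{\rc}{r^{\rm ch}}
\newcommand{\rma}{r^{\rm ma}}
\newcommand{\Hyp}[2]{\textup{($\mathrm A^{\mathrm{#1}}_{\mathrm{#2}}$)}}
\DeclareMathOperator{\inter}{int}

\title[Global Solutions and Blow-up for Heterogeneous Catalysis Models]
{Global Strong Solutions and Finite-Time Blow-up\\ for Heterogeneous Catalysis Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setlength{\parskip}{0.4\baselineskip}
\setlength{\parindent}{0pt}

\begin{abstract}
We study the model of Bothe, K\"ohne, Maier and Saal for a cylindrical pore with a catalytic wall. We prove that unique global strong $L^2$-solutions exist for all diffusivities if the surface chemistry controls mass and has intermediate sums of at most quadratic growth. Desorption may grow arbitrarily in the surface concentrations, and Langmuir's law is covered without a cut-off. The exponent two is optimal: for every larger exponent we construct a mass-conserving, entropy-dissipating chemistry for which a solution blows up in finite time. For the exponent three, this chemistry is a reversible mass action network in detailed balance. The same network produces blow-up in a classical reaction-diffusion system in two space dimensions.
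\end{abstract}
\maketitle

\section*{Introduction}

In a catalytic pore, a fluid carries chemical species to a solid wall. There they adsorb, diffuse and react, and the products return to the fluid. A continuum model of this process should have solutions for all times, and one may hope that conservation of mass and the second law of thermodynamics are enough to ensure this. We show that they are enough for bimolecular surface reactions, and that they are not for trimolecular ones.

We use the model of Bothe, K\"ohne, Maier and Saal \cite{BKMS}. Let $A\subset\R^2$ be a bounded simply connected $C^2$-domain. The pore $\Om=A\times(-h,h)$ has outer normal $\nu$, active surface $\Si=\pa A\times(-h,h)$, inlet $\Gin=A\times\{-h\}$ and outlet $\Gout=A\times\{h\}$. The bulk concentrations $c_i$ and surface concentrations $\theta_i$, $i=1,\dots,N$, satisfy
\begin{equation}\label{eq:cat}\tag{1}
\left\{\begin{aligned}
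\pa_tc_i+u\cdot\nabla c_i-d_i\Delta c_i&=0&&\text{in }(0,T)\times\Om,\\
\pa_t\theta_i-\delta_i\Delta_\Si\theta_i&=\rs_i(c,\theta)+\rc_i(\theta)&&\text{on }(0,T)\times\Si,\\
(u\cdot\nu)c_i-d_i\pa_\nu c_i&=\gin_i&&\text{on }(0,T)\times\Gin,\\
-d_i\pa_\nu c_i&=\rs_i(c,\theta)&&\text{on }(0,T)\times\Si,\\
\pa_\nu c_i&=0&&\text{on }(0,T)\times\Gout,\\
\pa_{\nu_\Si}\theta_i&=0&&\text{on }(0,T)\times\pa\Si,\\
c_i(0)=c_{0,i},\quad\theta_i(0)&=\theta_{0,i},
\end{aligned}\right.
\end{equation}
with constant diffusivities $d_i,\delta_i>0$. We always assume the following for every finite $T$. The function spaces are recalled in Section~\ref{sec:not}.

\Hyp{vel}{} The velocity $u\in\E^\Om(T)^3$ is solenoidal, with $u\cdot\nu\le0$ on $\Gin$, $u\cdot\nu=0$ on $\Si$ and $u\cdot\nu\ge0$ on $\Gout$.

\Hyp{data}{} The functions $-\gin_i\in\G^{\Gin}(T)$, $c_{0,i}\in H^1(\Om)$ and $\theta_{0,i}\in H^1(\Si)$ are bounded and nonnegative.

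Our conditions on the rates concern $c,\theta\in[0,\infty)^N$. Here $|y|=\sum_i|y_i|$ and $K>0$ is a constant.

\Hyp{}{F} The functions $\rs$ and $\rc$ are locally Lipschitz continuous.

\Hyp{}{N} If $c_i=0$, then $\rs_i\le0$. If $\theta_i=0$, then $\rs_i\ge0$ and $\rc_i\ge0$.

\Hyp{sorp}{B} For some nondecreasing $\omega:[0,\infty)\to[0,\infty)$,
\[-(1+|c|)\,\omega(|\theta|)\le\rs_i(c,\theta)\le K(1+|c|+|\theta|).\]

\Hyp{ch}{M} There are $m_i>0$ with $\sum_im_i\rc_i(\theta)\le K(1+|\theta|)$.

\Hyp{ch}{S} There are $\gamma\ge1$ and a lower triangular matrix $(q_{ij})$ with positive diagonal such that $\sum_{j\le i}q_{ij}\rc_j(\theta)\le K(1+|\theta|)^\gamma$ for all $i$.

\Hyp{ch}{E} For all $i$ we have $\rc_i(\theta)\le K\exp(|\theta|^{1/N})$.

\subsection*{Examples for sorption and reaction rates}
\begin{itemize}
\item[(S1)] Henry's law is $\rs_i=k_i^{\rm ad}c_i-k_i^{\rm de}\theta_i$, with $k_i^{\rm ad},k_i^{\rm de}\ge0$.
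\item[(S2)] Langmuir's law is $\rs_i=k_i^{\rm ad}c_i(1-\theta_i/\theta_{\infty,i})-k_i^{\rm de}\theta_i$, with $\theta_{\infty,i}>0$.
\item[(R1)] A \emph{bimolecular network} is a mass action network that conserves a positive mass $\sum_i m_i\theta_i$ and has at most two reactants in each reaction.
\item[(R2)] A \emph{balanced trimolecular network} is a finite set of reversible reactions $\alpha^l\rightleftharpoons\beta^l$, where $\alpha^l,\beta^l\in\mathbb N_0^N$ and $|\alpha^l|=|\beta^l|=3$, with the mass action rates
\[\rma(\theta)=\sum_lk_l\big(y^{\alpha^l}-y^{\beta^l}\big)(\beta^l-\alpha^l),\qquad y_i=\theta_i/\theta_i^{\rm eq},\qquad k_l,\theta^{\rm eq}_i>0.\]
We call $y_i$ the activities. The network is in detailed balance at $\theta^{\rm eq}$. It is quasi-positive and satisfies $\sum_i\rma_i=0$ and $\sum_i\rma_i\log y_i\le0$.
\end{itemize}

The main theorem of \cite{BKMS} gives global solutions for $\gamma=1$, polynomially growing $\rc$, and monotone sorption rates with $-k_i^{\rm de}\theta_i\le\rs_i\le k_i^{\rm ad}c_i$. The last remark of that paper asks whether (S2) can be treated without a cut-off. Augner and Bothe \cite{AB} allow Langmuir-type laws and some superlinear intermediate sums, but their global result keeps a two-sided linear bound on the sorption rate. For smooth domains without flow, Morgan and Tang \cite{MT} reach $\gamma=2$ and slightly more in three dimensions; see \cite{YT} for higher dimensions. They require the fluxes into the bulk to have intermediate sums of order less than $4/3$, which excludes the term $c_i\theta_i$ in (S2). On the other hand, they admit bulk reactions and superlinear adsorption, which we do not.

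For classical reaction-diffusion systems with mass control, quadratic growth gives global solutions in every dimension \cite{CGV,FMT,Sou}, and cubic growth does so in dimension one \cite{STY}. Pierre and Schmitt \cite{PS00,PS23} showed that mass control alone does not prevent blow-up. They reach every superquadratic exponent by taking the dimension large, and they have examples with particular larger exponents in low dimensions. Their nonlinearities do not come from reversible chemistry. Entropy-dissipating systems have global renormalized solutions \cite{Fi}. Whether their classical solutions can blow up, in particular for mass action networks, is stated as an open problem in \cite{AKT,HT}.

Our existence proof uses the triangular iteration surveyed in \cite{Pie} and the improved duality estimate of \cite{CDF}, as \cite{MT} does. Its new part is the pointwise bound \eqref{eq:key}, which needs no lower bound on $\rs$. For blow-up, we take from \cite{PS00,PS23} the idea of prescribing an explicit self-similar solution in the variables $T-t$ and $|x|^2$. The new parts are a planar profile for every $\gamma>2$ and its exact realization by reversible reactions.

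\section{Main Results}

Our first result concerns global existence.

\begin{theorem}[Global existence]\label{thm:global}
There is $\gamma^*>2$, depending only on $\max_i\delta_i/\min_i\delta_i$, with the following property. Assume \Hyp{}{F}, \Hyp{}{N}, \Hyp{sorp}{B}, \Hyp{ch}{M}, \Hyp{ch}{E}, and \Hyp{ch}{S} with $\gamma<\gamma^*$. Then for every $T>0$ system \eqref{eq:cat} has a unique bounded nonnegative strong solution
\[(c,\theta)\in\E^\Om(T)^N\times\E^\Si(T)^N.\]
\end{theorem}

The hypotheses of \cite[Theorem 1.3]{BKMS} imply ours, and (S2) is included; see Remark~\ref{rk:ex}. The next theorem shows that no exponent $\gamma>2$ works for all diffusivities, even if the chemistry is thermodynamically consistent.

\begin{theorem}[Blow-up]\label{thm:blow}
Let $\gamma>2$. There are $N$, diffusivities $\delta_i$ taking two values, a balanced trimolecular network, and a positive $\zeta\in C^\infty(\R^N\setminus\{0\})$, homogeneous of degree $\gamma-3$ and identically $1$ if $\gamma=3$, with the following property.

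Let $\rc=\zeta\rma$ and let $\rs$ be given by \textup{(S1)}. Let $\Om$, $d_i$, $u$, $\gin$, $c_0$ be as above, and let $x_0\in\Si$. For every sufficiently small $T>0$ there is a strictly positive Lipschitz function $\theta_0$ for which \eqref{eq:cat} has a nonnegative solution that is bounded and strong on $(0,T')$ for all $T'<T$, while
\[\lim_{t\uparrow T}\,(T-t)^{1/(\gamma-1)}\,\theta_i(t,x_0)\in(0,\infty)\qquad(i=1,\dots,N).\]
Moreover, $\theta_i\notin\E^\Si(T)$.
\end{theorem}

These rates satisfy all hypotheses of Theorem~\ref{thm:global} except $\gamma<\gamma^*$; condition \Hyp{ch}{S} holds with the identity matrix. The bulk phase is not the cause of the singularity.

\begin{corollary}\label{cor}
For the network and diffusivities of Theorem~\ref{thm:blow} with $\gamma=3$, the system $\pa_t\theta_i-\delta_i\Delta\theta_i=\rma_i(\theta)$ has a nonnegative solution with bounded data that blows up in finite time. This holds in every smooth bounded planar domain with Neumann conditions, and on $\R^n/\mathbb Z^n$ for every $n\ge2$.
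\end{corollary}

\begin{remark}
By \cite{FMT,STY}, neither the order three nor the dimension two can be lowered in Corollary~\ref{cor}. Our network is finite but not explicit. We make no claim about a single reversible reaction, or about the best exponent for given diffusivities.
\end{remark}

\section{Notation}\label{sec:not}

We write $\Om_T=(0,T)\times\Om$, $\Si_T=(0,T)\times\Si$ and $f^\pm=\max\{\pm f,0\}$. The constant $C$ may change from line to line. The surface $\Si$ is isometric to the product of a circle and an interval, and $\Delta_\Si$ is its Neumann Laplacian. For $\alpha,\delta>0$ we set
\[J_\delta^\alpha f(t)=\frac1{\Gamma(\alpha)}\int_0^t(t-s)^{\alpha-1}e^{\delta(t-s)\Delta_\Si}f(s)\,ds,\qquad J_\delta=J_\delta^1.\]

\subsection{Maximal Regularity Spaces}
For a domain or surface $G$ let
\begin{align*}
\E^G(T)&=H^1((0,T),L^2(G))\cap L^2((0,T),H^2(G)),\\
\W^G(T)&=H^1((0,T),H^1(G)')\cap L^2((0,T),H^1(G)),\\
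\G^G(T)&=H^{1/4}((0,T),L^2(G))\cap L^2((0,T),H^{1/2}(G)).
\end{align*}
Solutions in $\E$ are called strong, and solutions in $\W$ weak. Recall that $\E^\Om(T)\subset C([0,T],H^1(\Om))$. Elements of $\W^\Om(T)$ belong to $H^{1/2}((0,T),L^2(\Om))$, so their traces on $\Si$ lie in $\G^\Si(T)$; see \cite{LM}. Composition with Lipschitz functions preserves $\G^\Si(T)$.

\section{Linear Equations}

Consider the scalar bulk problem
\begin{equation}\label{eq:lin}
\begin{gathered}
\pa_tv+u\cdot\nabla v-d\Delta v=0\ \text{ in }\Om_T,\qquad v(0)=v_0,\\
(u\cdot\nu)v-d\pa_\nu v=\gin\text{ on }\Gin,\qquad d\pa_\nu v=\phi\text{ on }\Si,\qquad\pa_\nu v=0\text{ on }\Gout.
\end{gathered}
\end{equation}
Its weak form is $\langle\pa_tv,\psi\rangle+\mathfrak a(v,\psi)=\int_\Si\phi\psi-\int_{\Gin}\gin\psi$, where
\[\mathfrak a(v,\psi)=\int_\Om\big(d\nabla v\cdot\nabla\psi+\psi\,u\cdot\nabla v\big)-\int_{\Gin}(u\cdot\nu)v\psi.\]
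By \Hyp{vel}{}, this form is bounded on $H^1(\Om)$ uniformly in $t$, and $\mathfrak a(v,v)=d\|\nabla v\|_2^2+\frac12\int_{\pa\Om}|u\cdot\nu|v^2$. Hence square integrable data give a unique weak solution \cite{LM}. Testing with $v^-$ shows that $v\ge0$ if $v_0,\phi,-\gin\ge0$.

We also use the case $p=2$ of \cite[Proposition 3.1]{BKMS}. It states that $v\in\E^\Om(T)$ if $v_0\in H^1(\Om)$, $\gin\in\G^{\Gin}(T)$ and $\phi\in\G^\Si(T)$. It also states that the Neumann heat equation on $\Si$, with source in $L^2(\Si_T)$ and initial value in $H^1(\Si)$, has its solution in $\E^\Si(T)$. In addition we need pointwise bounds.

\begin{proposition}\label{prop:bulk}
Let $v_0,\gin,\phi$ be bounded and put $M_0=\|v_0\|_\infty+\|\gin\|_\infty$. For all sufficiently large $D$, the weak solution of \eqref{eq:lin} satisfies
\begin{align}
\|v(t)\|_{L^\infty(\Om)}&\le CM_0+C\int_0^t(t-s)^{-1/2}\|\phi(s)\|_{L^\infty(\Si)}\,ds,\label{eq:sup}\\
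v|_\Si&\le CM_0+CJ_D^{1/2}\phi^+.\label{eq:trace}
\end{align}
The constant $C$ and the threshold for $D$ do not depend on $v_0,\gin,\phi$.
\end{proposition}

\emph{Plan of the proof:} We first record properties of the heat flow on $\Si$. We then derive a Gaussian bound in the bulk and apply it to boundary sources.

\subsection{The Laplacian on the Surface}
By the method of images, the heat kernel $p_t(x,y)$ of $\Si$ is a sum of planar Gaussians $(4\pi t)^{-1}e^{-|x-y'|^2/4t}$. Therefore
\begin{equation}\label{eq:pt}
p_t(x,y)\ge\frac{e^{-\operatorname{dist}_\Si(x,y)^2/4t}}{4\pi t},\qquad p_{\delta t}\le\frac D\delta\,p_{Dt}\quad(\delta\le D),\qquad\Delta_\Si p_t\ge-\frac{p_t}t.
\end{equation}
The operators $J^\alpha_\delta$ are positive and satisfy $J_\delta^\alpha J_\delta^\beta=J_\delta^{\alpha+\beta}$. On $(0,T)$ we have
\begin{gather}
J_\delta^{\alpha+\beta}f\le\frac{\Gamma(\alpha)T^\beta}{\Gamma(\alpha+\beta)}J_\delta^\alpha f\qquad(f\ge0),\label{eq:order}\\
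J_\delta^\alpha:L^p(\Si_T)\to L^r(\Si_T)\ \text{ is bounded if }\ 0\le\tfrac1p-\tfrac1r<\tfrac\alpha2,\label{eq:young}
\end{gather}
the latter by Young's inequality. Maximal regularity reads
\begin{equation}\label{eq:mr}
\|\delta\Delta_\Si J_\delta f\|_{L^r(\Si_t)}\le M_r\|f\|_{L^r(\Si_t)},\qquad M_2=1,\qquad M_r\le Cr\quad(r\ge2),
\end{equation}
with absolute constants $M_r$. On $\R^2$ this is the Calder\'on--Zygmund estimate for the symbol $|\xi|^2/(i\tau+|\xi|^2)$; see \cite{FR}. It passes to $\Si$ by even reflection, periodic extension and a large cut-off. By the Riesz--Thorin theorem, $\limsup_{r\downarrow2}M_r\le1$.

If $\theta\in\E^\Si(T)$ satisfies the Neumann condition, then Duhamel's formula gives
\begin{equation}\label{eq:duh}
J_D(\pa_t-\delta\Delta_\Si)\theta=\theta-e^{Dt\Delta_\Si}\theta(0)+(D-\delta)\Delta_\Si J_D\theta\qquad(D,\delta>0).
\end{equation}

\begin{lemma}\label{lem:half}
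If in addition $\theta\ge0$ and $\delta\le D$, then
$J_D^{3/2}(\pa_t-\delta\Delta_\Si)\theta\ge-J_D^{1/2}\theta-C\|\theta(0)\|_\infty$.
\end{lemma}
\begin{proof}
The last inequality in \eqref{eq:pt} gives $J_D^{3/2}\Delta_\Si\theta\ge-\frac2DJ_D^{1/2}\theta$. Now apply $J_D^{1/2}$ to \eqref{eq:duh}.
\end{proof}

\subsection{Advection Terms}
\begin{lemma}\label{lem:gauss}
The evolution operators of \eqref{eq:lin} with $\gin=\phi=0$ are $L^\infty$-contractions. They have kernels
\[0\le k(t,x;s,y)\le G(t-s,x-y),\qquad G(t,x)=Ct^{-3/2}e^{-|x|^2/(Ct)}.\]
\end{lemma}
\begin{proof}
We use Davies' method \cite{Dav}. Let $v$ be a solution with $0\le v(s)\le M$. Testing with $(v-M)^+$ gives $0\le v\le M$ at later times. For $\lambda\in\R^3$ and $q\ge2$ put $w=e^{\lambda\cdot x}v$ and $z=w^{q/2}$, and test with $qe^{q\lambda\cdot x}v^{q-1}$. After integrating the advection term by parts, the boundary terms are
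$\int_{\pa\Om}(u\cdot\nu)z^2-q\int_{\Gin}(u\cdot\nu)z^2\ge0$. Hence
\[\frac d{dt}\|z\|_2^2+d\|\nabla z\|_2^2\le2dq^2|\lambda|^2\|z\|_2^2+q|\lambda|\,\|u\|_3\|z\|_6\|z\|_2.\]
With $\kappa=1+|\lambda|^2$, Sobolev's inequality yields $\frac d{dt}\|z\|_2^2+\frac d2\|z\|_{H^1}^2\le Cq^2\kappa\|z\|_2^2$. Moser's iteration with the exponents $q=2(5/3)^j$, followed by the case $q=2$, gives
\[\|w(t)\|_\infty\le C\Big(\kappa+\frac1{t-s}\Big)^{5/4}\|w\|_{L^2((s,t)\times\Om)}\le C(t-s)^{-3/4}e^{C\kappa(t-s)}\|w(s)\|_2.\]
The adjoint problem has the same form, with $-u$ in place of $u$ and with $\Gin$ and $\Gout$ interchanged. So the same bound holds from $L^1$ to $L^2$. Composing the two bounds, we get $k\le C(t-s)^{-3/2}e^{C\kappa(t-s)-\lambda\cdot(x-y)}$. Optimizing in $\lambda$ proves the claim.
\end{proof}

\subsection{Inhomogeneous Boundary Conditions}
\begin{proof}[Proof of Proposition~\ref{prop:bulk}]
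By linearity, positivity and Lemma~\ref{lem:gauss}, it suffices to treat $v_0=0$ and a bounded influx $\varphi\ge0$ on $\pa\Om$. On each face, spread $\varphi/\eps$ along the inner normals of length $\eps$. The resulting bulk sources converge weakly in $L^2((0,T),H^1(\Om)')$ to the boundary source, so the corresponding solutions converge weakly to $v$. Duhamel's formula and Lemma~\ref{lem:gauss} give, in the limit,
\[0\le v(t,x)\le\int_0^t\int_{\pa\Om}G(t-s,x-y)\,\varphi(s,y)\,dy\,ds\qquad\text{a.e.\ in }\Om_T.\]
Since $\int_{\pa\Om}G(t,x-y)\,dy\le Ct^{-1/2}$, this proves \eqref{eq:sup}. The right-hand side is continuous on $[0,T]\times\overline\Om$, so it also bounds the trace of $v$. On $\Si$ the Euclidean and intrinsic distances are comparable. By \eqref{eq:pt}, $G(t,x-y)\le Ct^{-1/2}p_{Dt}(x,y)$ for $x,y\in\Si$ and large $D$. This proves \eqref{eq:trace}.
\end{proof}

\section{Well-Posedness for Bounded Rates}

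In this section, $\rs$ and $\rc$ in \eqref{eq:cat} are replaced by locally Lipschitz functions $S,R:\R^{2N}\to\R^N$ which satisfy \Hyp{}{N} on $[0,\infty)^{2N}$.

\subsection{Nonnegativity of Concentrations}
\begin{lemma}\label{lem:pos}
Every bounded weak solution is nonnegative.
\end{lemma}
\begin{proof}
Compare the rates at $(c,\theta)$ with those at $(c^+,\theta^+)$. This gives $S_i\le C(|c^-|+|\theta^-|)$ where $c_i<0$, and $S_i+R_i\ge-C(|c^-|+|\theta^-|)$ where $\theta_i<0$. Test the equations with $-c_i^-$ and $-\theta_i^-$, sum over $i$, and use
\begin{equation}\label{eq:tr}
\|v\|_{L^2(\Si)}^2\le\eps\|\nabla v\|^2_{L^2(\Om)}+C\eps^{-1}\|v\|_{L^2(\Om)}^2\qquad(0<\eps\le1).
\end{equation}
Gronwall's lemma gives $c^-=0$ and $\theta^-=0$.
\end{proof}

\subsection{Existence of Solutions}
\begin{lemma}\label{lem:ex}
If $S,R$ are bounded and globally Lipschitz, there is a unique weak solution on $(0,T)$, and it is bounded and strong. For general $S,R$, a bounded weak solution is strong and is the only bounded weak solution.
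\end{lemma}
\begin{proof}
Insert a pair from $L^2(\Si_T)^{2N}$ into $S$ and $R$, solve the linear problems, and take $(c|_\Si,\theta)$. By the energy estimate and \eqref{eq:tr}, this map has Lipschitz constant at most $C\lambda^{-1/2}$ in the norm $\|e^{-\lambda t}\cdot\|_{L^2(\Si_T)}$, for $\lambda\ge1$. So it has a unique fixed point. This solution is bounded by \eqref{eq:sup} and the maximum principle on $\Si$. Since $S_i(c,\theta)\in\G^\Si(T)$, maximal regularity shows that it is strong. For the last assertion, cut off $S$ and $R$ outside the ranges of the solutions in question.
\end{proof}

\section{Global Well-Posedness}

Add to each row of $(q_{ij})$, in turn, large positive multiples of the preceding rows. This preserves \Hyp{ch}{S}, so we may assume that $q_{ij}>0$ for all $j\le i$. Put $\underline\delta=\min_i\delta_i$ and $\bar\delta=\max_i\delta_i$. Choose $q>2$ with
\begin{equation}\label{eq:q}
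M_q(1-\underline\delta/\bar\delta)<1,\qquad\text{and set}\quad\gamma^*=1+q/2.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Uniqueness follows from Lemma~\ref{lem:ex}. Let $\chi:\R^{2N}\to[0,1]$ be a compactly supported Lipschitz function that equals $1$ on a large ball. Set $S=\chi\,\rs(c^+,\theta^+)$ and $R=\chi\,\rc(\theta^+)$. By Lemmas~\ref{lem:pos} and~\ref{lem:ex}, the modified system has a bounded nonnegative strong solution on $(0,T)$. Multiplication by $\chi$ preserves all the assumed inequalities. It therefore suffices to bound this solution independently of $\chi$.

Fix $D\ge\bar\delta$ so large that \eqref{eq:trace} holds for all $d_i$. We write
\[J^\alpha=J_D^\alpha,\qquad H_i=\pa_t-\delta_i\Delta_\Si,\qquad\Theta=1+|\theta|,\qquad\cC=|c|\text{ on }\Si_T.\]
By \eqref{eq:pt}, $J_{\delta_i}f\le CJf$ for $f\ge0$.

\textbf{Step 1.} We claim that
\begin{equation}\label{eq:key}
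J\cC\le C(1+J^{1/2}\Theta)\qquad\text{a.e.\ on }\Si_T.
\end{equation}
Let $\mu=\sum_im_i\big(K(\cC+\Theta)-S_i\big)$. Each summand is nonnegative, so $(-S_i)^+\le\mu/m_i$. Thus \eqref{eq:trace} gives $\cC\le C+CJ^{1/2}\mu$. On the other hand, \Hyp{ch}{M} implies
\begin{equation}\label{eq:mass}
\mu+\sum_im_iH_i\theta_i\le C(\cC+\Theta).
\end{equation}
Apply $J^{3/2}$ to \eqref{eq:mass}, and use Lemma~\ref{lem:half} and \eqref{eq:order}. We obtain
\[J\cC\le C+CJ^{3/2}\mu\le C(1+J^{1/2}\Theta)+CJ^{1/2}(J\cC).\]
Now iterate this inequality. The remainders $C^kJ^{k/2}(J\cC)$ tend to zero because $\cC$ is bounded. Hence $J\cC\le\sum_{k\ge0}C^{k+1}J^{k/2}(1+J^{1/2}\Theta)$, and \eqref{eq:order} gives \eqref{eq:key}.

\textbf{Step 2.} Let $\rho=\sum_im_i\theta_i$ and $\eta=\sum_im_i(\bar\delta-\delta_i)\theta_i$, so that $0\le\eta\le(\bar\delta-\underline\delta)\rho$. Drop $\mu$ from \eqref{eq:mass} and apply $J_{\bar\delta}$. By \eqref{eq:duh} and \eqref{eq:key},
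\[0\le\rho\le C+CJ^{1/2}\Theta-\Delta_\Si J_{\bar\delta}\eta.\]
By \eqref{eq:mr} and \eqref{eq:q}, the last term can be absorbed in $L^q(\Si_t)$. So $Y(t)=\|\Theta\|^q_{L^q(\Si_t)}$ satisfies
\[Y(t)\le C+C\|J^{1/2}\Theta\|^q_{L^q(\Si_t)}\le C+C\int_0^t(t-s)^{-1/2}Y(s)\,ds.\]
The singular Gronwall lemma gives $\|\Theta\|_{L^q(\Si_T)}\le C$.

\textbf{Step 3.} Since $q_{ij}\ge0$, we have $\sum_{j\le i}q_{ij}H_j\theta_j\le C(\cC+\Theta^\gamma)$. Apply $J_{\delta_i}$ and use \eqref{eq:duh} and \eqref{eq:key}:
\[0\le\theta_i\le C\big(1+J^{1/2}\Theta+J\Theta^\gamma\big)+C\sum_{j<i}|\Delta_\Si J_{\delta_i}\theta_j|.\]
By \eqref{eq:mr} and induction on $i$, the norms in $L^r(\Si_T)$ satisfy
\begin{equation}\label{eq:boot}
\|\Theta\|_r\le Cr^{N-1}\big(1+\|J^{1/2}\Theta\|_r+\|J\Theta^\gamma\|_r\big)\qquad(2\le r<\infty),
\end{equation}
with $C$ independent of $r$. Choose $0<\eps<\min\{\frac14,\frac12-\frac{\gamma-1}q\}$, which is possible because $\gamma<\gamma^*$. Suppose that $\Theta$ is bounded in $L^p$ for some $p\ge q$, and note that $p>\gamma$. By \eqref{eq:young}, the bracket in \eqref{eq:boot} is then bounded whenever $0\le\frac1p-\frac1r\le\eps$. Starting from Step~2, we reach $1/p\le\eps$ in finitely many steps. The bracket is then bounded for $r=\infty$, and so
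\[\|\Theta\|_r\le Cr^{N-1}\qquad\text{for all }2\le r<\infty.\]

\textbf{Step 4.} Expanding the exponential, we find
\[\int_{\Si_T}\exp(3\Theta^{1/N})\le C+\sum_{k\ge2N}\frac{C^kk^{k(N-1)/N}}{k!}\le C.\]
By \Hyp{ch}{E}, \eqref{eq:key} and \eqref{eq:young},
\[\theta_i\le C+CJ\big(\cC+\Theta+\exp(\Theta^{1/N})\big)\le C.\]

\textbf{Step 5.} Only now do we use the lower bound in \Hyp{sorp}{B}. Since $\theta$ is bounded, it gives $|S_i|\le C(1+\cC)$. Estimate \eqref{eq:sup} and the singular Gronwall lemma then bound $c$ in $L^\infty(\Om_T)$, and with it the trace of $c$.
\end{proof}

\begin{remark}[Sorption and reaction examples]\label{rk:ex}
Both (S1) and (S2) satisfy \Hyp{}{N} and \Hyp{sorp}{B}. For (S2) it does not matter that the chemistry may push $\theta_i$ above $\theta_{\infty,i}$. This answers the question in \cite{BKMS}. The desorption term may also be multiplied by any positive locally Lipschitz function of $\theta$.

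Networks of type (R1) satisfy \Hyp{ch}{S} with $\gamma=2$ and the identity matrix. If $\gamma=1$, the last row of the positive matrix constructed above gives \Hyp{ch}{M}. Hence the rates admitted in \cite[Theorem 1.3]{BKMS} satisfy all our hypotheses.
\end{remark}

\section{Finite-Time Blow-up}

Fix $\gamma>2$ and put $a=1/(\gamma-1)\in(0,1)$. For $t<T$ and $x\in\R^2$ let
\[\tau=T-t,\qquad s=x_1^2+x_2^2,\qquad\varrho=\tau+s,\qquad z=\tau/\varrho.\]
Let $\cH^b$ be the space of functions $\varrho^bP(z)$ with $P\in C^\infty[0,1]$; we call $P$ the \emph{profile}. These are the functions of $(\tau,s)$ that are smooth on $[0,\infty)^2\setminus\{0\}$ and homogeneous of degree $b$. Inequalities between them are understood on this set.

The operators $\pa_t=-\pa_\tau$ and $\Delta=4(s\pa_s^2+\pa_s)$ map $\cH^b$ to $\cH^{b-1}$ and preserve polynomial profiles. Define $L_\delta$ by $(\pa_t-\delta\Delta)(\varrho^{-a}P)=\varrho^{-a-1}L_\delta P$. It is a second-order operator with polynomial coefficients and principal part $-4\delta z^2(1-z)\pa_z^2$, and
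\begin{equation}\label{eq:L}
L_\delta z^k=-kz^{k-1}+\big((a+k)-4\delta(a+k)^2\big)z^k+4\delta(a+k)(a+k+1)z^{k+1}.
\end{equation}

\begin{proposition}\label{prop:profile}
There are a balanced trimolecular network, diffusivities $\delta_i$ taking two values, and polynomials $P_1,\dots,P_N$ that are positive on $[0,1]$, with $P_5$ constant, such that
\[L_{\delta_i}P_i=\rma_i(P_1,\dots,P_N)\qquad(i=1,\dots,N).\]
\end{proposition}

\emph{Plan of the proof:} We first find four profiles that conserve mass. We then produce them by reversible reactions whose rate coefficients depend on $z$. Finally, we replace these coefficients by the concentrations of further species, which act as catalysts and must themselves be produced by the network.

\subsection{Mass-Conserving Profiles}
\begin{lemma}\label{lem:core}
There are $\delta\in(0,1)$ and polynomials $P_1,\dots,P_4$, positive on $[0,1]$ and with $P_4=\delta$, such that $F_1=L_{1/\delta}P_1$ and $F_i=L_\delta P_i$, $i=2,3,4$, satisfy
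\[F_1+F_2+F_3+F_4=0,\qquad F_3>F_1^+,\qquad F_4>0\qquad\text{on }[0,1].\]
\end{lemma}
\begin{proof}
For $f\in\cH^{-a-1}$ let $\cI f(\tau,s)=\int_\tau^\infty f(\tau',s)\,d\tau'$. Then $\cI f\in\cH^{-a}$ and $\pa_t\cI f=f$. For small $\eps>0$ put $\Lambda=\log(1/\eps)\ge1$ and
\[m=\varrho^{-a}(1+\ell)\in\cH^{-a},\qquad\ell=\log\frac{\eps\tau+s}{\eps\varrho}.\]
We have $0\le\ell\le\Lambda$, $0\le s\pa_s\ell\le1$ and $\Delta\ell=4\eps\tau(\eps\tau+s)^{-2}-4\tau\varrho^{-2}$. Hence, with $C_0$ independent of $\eps$,
\[|\Delta m-f_0|\le C_0\Lambda\varrho^{-a-1},\qquad\text{where }f_0=\frac{4\eps\tau\varrho^{-a}}{(\eps\tau+s)^2}\ge0.\]
So $f=f_0-3C_0\Lambda\varrho^{-a-1}$ satisfies $f<\Delta m$ and $f<2\Delta m$. For $\tau'\ge\varrho/\eps$ we have $s\le\eps\tau'$, and thus $f_0(\tau',s)\ge(2\tau')^{-a}/(\eps\tau')$. It follows that
\[\cI f\ge a^{-1}\big(2^{-a}\eps^{a-1}-3C_0\Lambda\big)\varrho^{-a}.\]
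Since $a<1$, we can fix $\eps$ so that $\cI f>0$. Now define
\[w(\tau,s)=\int_0^\infty\big(m(\tau+\tau',s)-m(\tau',0)\big)\,d\tau'\in\cH^{1-a},\qquad Z=\cI(\Delta m-f)\in\cH^{-a}.\]
The first integrand is $O(\tau'^{-a})$ at zero and $O(\tau'^{-a-1})$ at infinity. We have $\pa_tw=m$ and $\Delta w=\cI\Delta m$. Therefore
\begin{equation}\label{eq:open}
\pa_tw>0,\qquad0<Z<\Delta w,\qquad\pa_tZ>0,\qquad\pa_tZ>-\Delta\pa_tw.
\end{equation}
These inequalities persist when the profiles of $w$ and $Z$ are replaced by polynomials that are close in $C^3[0,1]$. Make this replacement. Let $P_i$ be the profiles of
\[\theta_1=\frac{\pa_tw-\delta\Delta w}{\delta^{-1}-\delta},\qquad\theta_2=\Delta w-Z-\theta_1,\qquad\theta_3=Z-\theta_4,\qquad\theta_4=\delta\varrho^{-a}.\]
Then $\sum_i\theta_i=\Delta w$ and $\delta^{-1}\theta_1+\delta(\theta_2+\theta_3+\theta_4)=\pa_tw$, which gives $\sum_iF_i=0$. As $\delta\to0$, the polynomials $P_1/\delta$, $F_1$ and $F_3$ converge to the profiles of $\pa_tw$, $-\Delta\pa_tw$ and $\pa_tZ$, and $F_4/\delta\to a$. By \eqref{eq:open}, every small $\delta$ works.
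\end{proof}

\subsection{Reactions with Variable Coefficients}
We use the reactions $X_i\rightleftharpoons X_j$, $1\le i<j\le4$, and $2X_2\rightleftharpoons X_1+X_3$. Let $\mathbf e_i$ be the unit vectors of $\R^4$.

\begin{lemma}\label{lem:flux}
There are positive constant multiples $y_i$ of $P_i$, and polynomials $R_0,R_{ij}$ that are positive on $[0,1]$, such that
\begin{equation}\label{eq:flux}
F=R_0\,(y_2^2-y_1y_3)(\mathbf e_1-2\mathbf e_2+\mathbf e_3)+\sum_{i<j}R_{ij}\,(y_i-y_j)(\mathbf e_j-\mathbf e_i).
\end{equation}
\end{lemma}
\begin{proof}
Take $y_1=\lambda P_1$, $y_2=P_2$ and $y_3=\lambda^{-2}P_3$ with $\lambda$ large, and let $y_4$ be a small positive constant. Then $y_1>y_2>y_3>y_4$ and $y_2^2>y_1y_3$ on $[0,1]$. We choose $y_4$ different from the values of $y_1$ at the finitely many complex zeros of $y_1-y_2$.

For small $\eps>0$, the continuous fluxes
\begin{gather*}
f_0=\tfrac12(F_3+F_1^+),\qquad f_{13}=f_{14}=f_{34}=\eps,\\
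f_{12}=f_0-F_1-2\eps,\qquad f_{23}=F_3-f_0,\qquad f_{24}=F_4-2\eps
\end{gather*}
are positive on $[0,1]$. They satisfy $F=f_0(\mathbf e_1-2\mathbf e_2+\mathbf e_3)+\sum f_{ij}(\mathbf e_j-\mathbf e_i)$. Dividing them by the activity differences, we get a positive continuous solution $R^0$ of \eqref{eq:flux}.

Both sides of \eqref{eq:flux} have component sum zero. So we may omit the second component and write the equation as $\cM R=\widehat F$, with a polynomial $3\times7$ matrix $\cM$. At no $z\in\mathbb C$ are all four $y_i(z)$ equal. Hence the graph with the edges $\{ij:y_i(z)\ne y_j(z)\}$ is connected, and $\cM(z)$ has rank three. The $3\times3$ minors of $\cM$ are therefore coprime, and $\cM$ has a polynomial right inverse $\cM^\dagger$. Let $\widetilde R$ be a polynomial vector that is uniformly close to $R^0$ on $[0,1]$. Then $R=\widetilde R+\cM^\dagger(\widehat F-\cM\widetilde R)$ is a polynomial solution. It is close to $R^0$, hence positive.
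\end{proof}

\subsection{Catalysts}
Let $\cP_n$ be the space of real polynomials of degree at most $n$. For a finite set $\cX\subset\cP_n$, let $\cK_1\subset\cP_n$ be the convex cone generated by $\cX$. Let $\cK_2\subset\cP_{2n}$ be the convex cone generated by the products $PQ$ with $P,Q\in\cX$. Interiors are taken in $\cP_n$ and $\cP_{2n}$, respectively.

\begin{lemma}\label{lem:cone}
Let $I$ be a compact interval, and let $B\in\cP_n$ be negative on $\R\setminus I$. Let $\cX_0\subset\cP_n$ be a finite set of polynomials that are positive on $I$, with $1\in\cX_0$. Then there is a finite set $\cX$ with $\cX_0\cup\{B\}\subset\cX\subset\cP_n$ such that $1\in\inter\cK_1$, and such that every $P\in\cX\setminus\{B\}$ is positive on $I$ and lies in $\inter\cK_2$.
\end{lemma}
\begin{proof}
Give $\cP_n$ a Euclidean norm. Let $\cB$ be a union of closed balls centered at the elements of $\cX_0$, so small that all elements of $\cB$ are positive on $I$. Let $\cK$ be the convex cone generated by products of two elements of $\cB\cup\{B\}$. We claim that $\cB\subset\inter\cK$.

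Suppose that $P\in\cB$ is not an interior point of $\cK$. Then there is a linear functional $\Lambda\ne0$ on $\cP_{2n}$ with $\Lambda\ge0$ on $\cK$ and $\Lambda(P)\le0$. The functional $Q\mapsto\Lambda(PQ)$ is nonnegative on the ball around $1$ and nonpositive at its center. So it vanishes identically.

Let $P_0$ be the center of one of the balls containing $P$. For each $Q\in\cB$, the functional $R\mapsto\Lambda(RQ)$ attains its minimum over this ball at $P$. It is therefore a multiple of $\langle\,\cdot\,,P-P_0\rangle$. Since $\cB$ spans $\cP_n$, the nonzero symmetric form $\Lambda(RQ)$ has rank one. Thus
\[\Lambda(RQ)=\varphi(R)\varphi(Q)\]
for a linear functional $\varphi\ne0$; the sign is positive because $\Lambda(Q^2)\ge0$ on $\cB$. We have $\varphi(P)=0$, and $\varphi$ does not change sign on $\cB\cup\{B\}$. In particular $\varphi(1)\ne0$.

The identities $\varphi(1)\varphi(z^{k+1})=\varphi(z)\varphi(z^k)$ for $k<n$ now show that $\varphi(Q)=\varphi(1)Q(z_*)$ for some $z_*\in\R$. Since $P(z_*)=0$, we have $z_*\notin I$. But then $\varphi(B)$ and $\varphi(1)$ have opposite signs. This contradiction proves the claim.

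Each point of $\cB$ thus lies in the interior of a cone generated by finitely many products. By compactness, finitely many products suffice for all of $\cB$. Let $\cX$ consist of their factors, of $\cX_0\cup\{B\}$, and of the vertices of a simplex in $\cB$ that has $1$ in its interior.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:profile}]
\textbf{Step 1.} We choose the catalysts. Take $\eta\in(0,1)$ so small that $R_0$, all $R_{ij}$ and $L_\delta1=F_4/\delta$ are positive on $I=[-\eta,1+\eta]$. Put
\[B=(z+\eta)(1+\eta-z)\big(1+(3-z)^{2l}\big).\]
This polynomial is positive on $[0,1]$ and negative outside $I$. At both endpoints of $I$ we have $B=0$, and $B''/B'\to-\infty$ as $l\to\infty$. At these points
\[L_\delta B=B'\,\big(-4\delta z^2(1-z)B''/B'+O(1)\big),\]
and $B'$ has the sign of $1-z$. So we can fix $l$ such that $L_\delta B>0$ at both endpoints. Then $R_B=L_\delta B+M_0B$ is positive on $I$ for some large $M_0$.

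Apply Lemma~\ref{lem:cone} to $\cX_0=\{1,R_0,R_{ij},L_\delta1,R_B\}$, with $n$ so large that these polynomials and $B$ lie in $\cP_n$. All elements of the resulting set $\cX$ are positive on $[0,1]$.

\textbf{Step 2.} We find production and decay coefficients for each $P\in\cX$. Let
\[\ell=M-4\delta(a+n)(a+n+1)z,\qquad G_P=L_\delta P+\ell P.\]
By \eqref{eq:L}, $G_P\in\cP_n$. For large $M$, the polynomial $\ell$ and all $G_P$ lie in $\inter\cK_2$. Indeed, $\ell/M\to1$ and $G_P/M\to P$, which settles the case $P\neq B$. For $P=B$, write $G_B=R_B+(\ell-M_0)B$ and note that $\ell-M_0\in\cK_1$ for large $M$.

Fix such an $M$. For small $\kappa>0$, the polynomials
\[\alpha_P=\frac{G_P-\kappa\ell}{1-\kappa^2},\qquad\beta_P=\frac{\ell-\kappa G_P}{1-\kappa^2}\]
lie in $\cK_2\cap\cP_n$. Multiplying out gives
\begin{equation}\label{eq:catalyst}
\alpha_P(1-\kappa P)-\beta_P(P-\kappa)=L_\delta P.
\end{equation}

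\textbf{Step 3.} We divide the mass of $X_4$. Since $1\in\inter\cK_1$, there are $\eps_P>0$ such that $\sum_{P\in\cX}\eps_PP$ is a constant $\eps$. We scale them so that $\eps<\delta/2$ and
\[f_{45}=\tfrac\delta2L_\delta1-\sum_{P\in\cX}\eps_P\beta_P(P-\kappa)\in\cK_2.\]
This is possible because $L_\delta1\in\inter\cK_2$ and the sum lies in $\cP_{2n}$.

Introduce new species $X_5$ and $X_P$, $P\in\cX$. All species have diffusivity $\delta$, except $X_1$, which has diffusivity $1/\delta$. The species $X_1,X_2,X_3$ keep their profiles and activities. The others are given the following ones:
\[\begin{array}{c|ccc}
&X_4&X_P&X_5\\\hline
\text{profile}&\delta/2-\eps&\eps_PP&\delta/2\\
\text{activity}&y_4&\kappa y_4P&\kappa^2y_4
\end{array}\]
Each activity is a positive constant multiple of the profile, and this defines $\theta^{\rm eq}$. The profiles in the table add up to $\delta$. Hence the polynomials $L_{\delta_i}P_i$ of all species still have sum zero.

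Keep the seven fluxes of \eqref{eq:flux}, and add the fluxes
\[\eps_P\alpha_P(1-\kappa P)\ \text{ for }X_4\to X_P,\qquad\eps_P\beta_P(P-\kappa)\ \text{ for }X_P\to X_5,\qquad f_{45}\ \text{ for }X_4\to X_5.\]
The balances of $X_1,X_2,X_3$ hold by \eqref{eq:flux}. That of $X_P$ holds by \eqref{eq:catalyst}, and that of $X_5$ by the definition of $f_{45}$. The balance of $X_4$ follows, because every reaction conserves the total.

\textbf{Step 4.} The flux of each conversion $X\to X'$ is now the difference of the activities of $X$ and $X'$, multiplied by an element of $\cK_2$. Expand this element into products $PQ$ with positive coefficients. Since $P$ and $Q$ are positive multiples of the activities of $X_P$ and $X_Q$, each term is the mass action flux of
\[X+X_P+X_Q\rightleftharpoons X'+X_P+X_Q\]
with a positive constant $k_l$. In the same way, the first term of \eqref{eq:flux} is the flux of $2X_2+X_{R_0}\rightleftharpoons X_1+X_3+X_{R_0}$. These reactions form a network of type (R2).
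\end{proof}

\subsection{Localization}
Let $P=(P_1,\dots,P_N)$ be the profiles from Proposition~\ref{prop:profile}, and let $\cD=\operatorname{diag}(\delta_i)$. Choose a positive $\zeta\in C^\infty(\R^N\setminus\{0\})$, homogeneous of degree $\gamma-3$, which equals $(\theta_5/P_5)^{\gamma-3}$ on the cone over $P([0,1])$. If $\gamma=3$, take $\zeta=1$. Then $f=\zeta\rma$ belongs to $C^2(\R^N)$ and is homogeneous of degree $\gamma$. Since $a\gamma=a+1$, the function $\theta^*=\varrho^{-a}P(z)$ solves
\[H\theta^*=f(\theta^*)\quad\text{for }t<T,\ x\in\R^2,\qquad\text{where }H=\pa_t-\cD\Delta.\]
We transplant $\theta^*$ to $\Si$ by the standard method of correcting finitely many unstable modes; compare \cite{CRS}. Let $T\le1$, $V=f'(\theta^*)$ and $\|v\|_b=\sup_{0\le t<T}\tau^b\|v(t)\|_\infty$. The constants below do not depend on $T$.

\begin{lemma}\label{lem:inv}
There are $b\in(0,a)$ and a linear map that assigns to each $g\in C([0,T),C_0(\R^2)^N)$ with $\|g\|_{b+1}<\infty$ a mild solution $v$ of $Hv=Vv+g$ such that $\|v\|_b+\|\nabla v\|_{b+1/2}\le C\|g\|_{b+1}$. The value $v(0)$ is not prescribed.
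\end{lemma}
\begin{proof}
Put $\sigma=-\log\tau$, $\xi=x/\sqrt\tau$ and $v(t,x)=\phi(\sigma,\xi)$. The equation becomes
\[\pa_\sigma\phi=\cD\Delta\phi-\tfrac12\xi\cdot\nabla\phi+\cV\phi+G,\qquad G=\tau g.\]
Here $\cV=zf'(P(z))$ is independent of $\sigma$ and tends to zero as $|\xi|\to\infty$. The first two terms generate the contraction semigroup
\[(E_0(\sigma)\phi)(\xi)=\big(e^{(1-e^{-\sigma})\cD\Delta}\phi\big)(e^{-\sigma/2}\xi)\]
on $C_0(\R^2)^N$, and $\|\nabla E_0(\sigma)\|\le C\sigma^{-1/2}$ for $\sigma\le1$. Let $E$ be the semigroup with $\cV$ included. The operator
\[E(1)-E_0(1)=\int_0^1E_0(1-r)\,\cV\, E(r)\,dr\]
maps the unit ball to a set of uniformly Lipschitz functions that decay uniformly at infinity. It is therefore compact. So the spectrum of $E(1)$ outside the closed unit disc is discrete. Choose $b\in(0,a)$ such that the circle of radius $e^b$ avoids it. Let $\Pi$ be the finite-rank spectral projection for the exterior of this circle. For some $\eps>0$ and all $\sigma\ge0$,
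\[\|E(\sigma)(1-\Pi)\|\le Ce^{(b-\eps)\sigma},\qquad\|E(-\sigma)\Pi\|\le Ce^{-(b+\eps)\sigma}.\]
Extend $G$ by zero to $\sigma<-\log T$, so that $\|G(\sigma)\|_\infty\le e^{b\sigma}\|g\|_{b+1}$ on $\R$. Then
\[\phi(\sigma)=\int_{-\infty}^\sigma E(\sigma-r)(1-\Pi)G(r)\,dr-\int_\sigma^\infty E(\sigma-r)\Pi G(r)\,dr\]
is a mild solution on $\R$, and $\|\phi(\sigma)\|_\infty\le Ce^{b\sigma}\|g\|_{b+1}$. Duhamel's formula for $E_0$ on $[\sigma-1,\sigma]$ gives the same bound for $\nabla\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blow}]
Identify a neighborhood of $x_0$ isometrically with a planar disc centered at $0$. Let $\chi$ be a smooth cut-off function supported in this disc, with $0\le\chi\le1$ and $\chi=1$ near $0$. Put $\bar\theta=\chi\theta^*+(1-\chi)(1,\dots,1)$. Its components are bounded below by a positive constant that does not depend on $T$.

For $w\in C([0,T),C(\overline\Si)^N)$ with $\|w\|_b\le1$, let $v$ be given by Lemma~\ref{lem:inv} with $g=\chi Vw$. Set
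\[p=\chi v+w,\qquad\theta=\bar\theta+p.\]
Since $|V|\le C/\tau$, we have $\|p\|_b+\|\nabla v\|_{b+1/2}\le C\|w\|_b$.

Let $c$ solve the bulk equations of \eqref{eq:cat} with this $\theta$ and with (S1). For $\beta\in\{a,b\}$ we have $\int_0^t(t-t')^{-1/2}(T-t')^{-\beta}\,dt'\le2\sqrt T\,\tau^{-\beta}$. So for small $T$, estimate \eqref{eq:sup} and the contraction principle show that $c$ exists and is an affine function of $w$. Moreover, $\|c\|_a\le C$, and the linear part of $w\mapsto c$ is bounded in $\|\cdot\|_b$.

The surface equation is equivalent to $Hw=\cN(w)$, where $\cN=\cN_1+\dots+\cN_4$ and
\begin{align*}
\cN_1&=f(\bar\theta)-H\bar\theta,\\
\cN_2&=f'(\bar\theta)p-\chi Vv-\chi^2Vw+\cD(2\nabla\chi\cdot\nabla v+v\Delta\chi),\\
\cN_3&=f(\bar\theta+p)-f(\bar\theta)-f'(\bar\theta)p,\\
\cN_4&=\rs(c,\theta).
\end{align*}
The terms $\cN_1$ and $\cN_2$ vanish near $x=0$. Away from that point, $\theta^*$ and its derivatives are bounded. Hence $|\cN_1|\le C$, and the linear term satisfies $|\cN_2|\le C\tau^{-b-1/2}\|w\|_b$. Next, $|\bar\theta|+|p|\le C\tau^{-a}$ and $|f''(y)|\le C|y|^{\gamma-2}$, with $a(\gamma-2)=1-a$. This gives
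\[|\cN_3(w)-\cN_3(\tilde w)|\le C\tau^{a-1-2b}\|w-\tilde w\|_b.\]
Together with the bounds on $c$, we obtain
\[\|\cN(0)\|_{b+1}\le CT^{b+1-a},\qquad\|\cN(w)-\cN(\tilde w)\|_{b+1}\le C\big(T^{1/2}+T^{a-b}\big)\|w-\tilde w\|_b.\]
We also have $\|J_{\delta_i}g\|_b\le b^{-1}\|g\|_{b+1}$. So for small $T$, the map $w\mapsto(J_{\delta_i}\cN_i^{\rm c}(w))_i$, where $\cN_i^{\rm c}$ is the $i$-th component of $\cN$, is a contraction of the unit ball. Its fixed point satisfies $w(0)=0$ and $\|w\|_b\le CT^{b+1-a}$.

The initial value $\theta_0=\bar\theta(0)+\chi v(0)$ is Lipschitz. Since $|v(0)|\le CT^{-b}\|w\|_b\le CT^{1-a}$, it is strictly positive for small $T$. The pair $(c,\theta)$ is a bounded weak solution of \eqref{eq:cat} on $(0,T')$ for each $T'<T$. By Lemmas~\ref{lem:pos} and~\ref{lem:ex}, it is nonnegative and strong.

Near $x_0$ we have $\theta=\theta^*+O(\tau^{-b})$ with $b<a$. Hence $\tau^a\theta_i(t,x_0)\to P_i(1)>0$. Also $\theta_i\ge\tau^{-a}/C$ for $s\le\tau$ and small $\tau$, so $\theta_i\notin L^{2/a}(\Si_T)$. Since $\Si$ is two-dimensional, $\E^\Si(T)$ embeds into every $L^r(\Si_T)$ with $r<\infty$. Thus $\theta_i\notin\E^\Si(T)$.
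\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Omit $c$ and $\cN_4$ in the preceding proof. The construction then uses only that the surface contains a flat disc, and that its heat semigroup is a contraction on continuous functions. It therefore applies to smooth bounded planar domains and to $\R^2/\mathbb Z^2$. For $n>2$, take solutions that do not depend on $x_3,\dots,x_n$.
\end{proof}

\end{document}
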